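\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{defini}[theorem]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
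\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\MT}{MT}

\title[A relative Andr\'e-Pink-Zannier theorem]{Heights on flag bundles and a relative Andr\'e-Pink-Zannier theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend generalised Hecke orbits from a Shimura variety to its automorphic flag bundles, allowing points of which only a part of the Hodge structure is prescribed. We prove that a generic subvariety of such a bundle meets an extended orbit in a Zariski dense set only if its Betti map is generically a submersion. This is unconditional for Shimura varieties of abelian type. For the others, we treat generalised Hecke orbits of flags under the weakly adelic Mumford-Tate hypothesis. The generalised Andr\'e-Pink-Zannier statement is the case where the fibres of the bundle are points. The main ingredient is a subpolynomial height bound, which also applies to certain typical intersections.
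\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The starting point of this article is the following conjecture.

\begin{conj}[Generalised Andr\'e-Pink-Zannier]\label{APZ}
An irreducible subvariety of a Shimura variety which meets a generalised Hecke orbit in a Zariski dense set is weakly special.
\end{conj}

Richard and Yafaev proved it in~\cite{RY1} under the weakly adelic Mumford-Tate hypothesis, and in~\cite{RY2} for Shimura varieties of abelian type. We show that it is the simplest instance of a statement about bundles of flag varieties. In~$\cA_g$, the conjecture deals with abelian varieties isogenous to a given~$B$. Our theorem deals with abelian varieties~$A$ which merely contain an abelian subvariety isogenous to~$B$, and it records the position of the tangent space of this subvariety in~$\Lie A$.

\subsection{Main result}\label{sec:main}
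Let~$G$ be the group of an adjoint Shimura datum, $X$ a connected component of its symmetric space, and~$S=\Gamma\backslash X$ a connected Shimura variety of neat level. A point~$x\in X$ determines a decomposition~$\fg_\CC=\fp_x^-\oplus\fk_x\oplus\fp_x^+$ with~$\fp^+_x=T_xX$, and an element~$\mu_x\in\fk_x$ acting by~$-1,0,1$ on the three summands.

We fix~$x_*\in X$ and~$\xi_*\in\fk_{x_*}\cap i\fg_\RR$ such that
\begin{equation}\label{positive}
\text{the eigenvalues of $\operatorname{ad}\xi_*$ are rational, and are $\geq0$ on $\fp^+_{x_*}$.}
\end{equation}
Let~$Y$ be the $G(\RR)^+$-orbit of the pair~$(x_*,\xi_*)$. Then~$F=\Gamma\backslash Y$ is an algebraic variety over~$\Qb$, and~$F\to S$ is a bundle of flag varieties (\S\ref{sec:flag}). The \emph{Betti map}~$\beta:(x,\xi)\mapsto\xi$ sends~$Y$ onto an adjoint orbit, whose real dimension we denote by~$2n$. There are two basic examples.
\begin{enumerate}
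\item[(A)] If~$\xi_*=\mu_{x_*}$, then~$F=S$ and~$n=\dim S$.
\item[(B)] Let~$S=\cA_g$, with a level structure. Let~$\xi_*$ act on~$H_1(A,\CC)$ by~$1$ on a $b$-dimensional subspace of~$\Lie A$, by~$-1$ on its complex conjugate, and by~$0$ on the orthogonal of these two. Then~$F$ is the bundle of $b$-dimensional subspaces of~$\Lie A$, and
\[
n=b(g-b)+c_b,\qquad c_b:=gb-\tfrac12b(b-1).
\]
\end{enumerate}

Let~$W\subseteq F$ be an irreducible subvariety. We call~$W$ \emph{generic} if its image in~$S$ lies in no proper weakly special subvariety. We denote by~$2\rk W$ the largest rank of~$d\beta$ on the inverse image in~$Y$ of the smooth locus of~$W$. Thus~$\rk W\leq\min\{n,\dim W\}$.

Let~$x_0$ be a Hodge generic point of a Shimura datum~$(M_0,X_0)$, and~$T_0\leq M_{0,\CC}$ a maximal torus which preserves the Hodge filtration of~$x_0$. In Definition~\ref{def:orbit} we introduce two subsets of~$F$. The \emph{generalised Hecke orbit} of~$(x_0,\xi_0)$, for~$\xi_0\in\Lie T_0$, is obtained by transporting~$(x_0,\xi_0)$ along morphisms~$M_0\to G$. The \emph{extended Hecke orbit} of~$(x_0,T_0)$ is much larger. For its points, the centre of the Mumford-Tate group is arbitrary, and so are the simple factors which commute with~$\xi$.

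\begin{theorem}\label{main}
Let~$W\subseteq F_\CC$ be a generic irreducible subvariety. Assume one of the following.
\begin{enumerate}
\item[(i)] The data~$(G,X)$ and~$(M_0,X_0)$ are of abelian type, and~$W$ meets the extended Hecke orbit of~$(x_0,T_0)$ in a Zariski dense set.
\item[(ii)] The point~$x_0$ satisfies the weakly adelic Mumford-Tate hypothesis of~\cite[\S6.1]{RY1}, and~$W$ meets the generalised Hecke orbit of~$(x_0,\xi_0)$ in a Zariski dense set.
\end{enumerate}
Then~$\rk W=n$. In particular~$\dim W\geq n$.
\end{theorem}

In example~(A) the conclusion reads~$W=S$. Applied inside the weakly special closure of a subvariety, case~(ii) gives the main theorem of~\cite{RY1}, and case~(i) gives the abelian type theorems of~\cite{RY2} and~\cite{RY3}. Other choices of~$\xi_*$ give the following unconditional statements.

\begin{cor}\label{cor:forms}
Let~$A_0$ be a principally polarised complex abelian variety with Mumford-Tate group~$GSp_{2g}$, and~$\omega_0\neq0$ a holomorphic $1$-form on~$A_0$. Consider the pairs~$(A,\CC f^*\omega_0)$, where~$f:A\to A_0$ is an isogeny. Every infinite set of such pairs is Zariski dense in the projectivised Hodge bundle over~$\cA_g$.
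\end{cor}

Fix a complex abelian variety~$B$. We say that an abelian variety is \emph{of type~$B$} if each of its simple factors has complex multiplication or is isogenous to a factor of~$B$.

\begin{cor}\label{cor:factor}
Let~$V\subseteq\cA_g$ be irreducible, Hodge generic and of positive dimension, and let~$1\leq b\leq g$. Let~$\Sigma_b$ be the set of~$s\in V$ such that~$A_s$ has an abelian subvariety of type~$B$ and of dimension at least~$b$.
\begin{enumerate}
\item The set~$\Sigma_b$ is Zariski dense in~$V$ if and only if~$\dim V\geq c_b$.
\item Assume that~$\dim V=c_b$ and that~$V$ and~$B$ are defined over~$\Qb$. For every~$d$, the algebraic points of~$\Sigma_b$ of degree at most~$d$ are not Zariski dense in~$V$.
\end{enumerate}
\end{cor}

For instance~$c_3=3g-3$. Hence, for~$g\geq4$, the curves whose Jacobian has a CM factor of dimension at least~$4$ are not Zariski dense in~$\mathcal M_g$. Those with a CM factor of dimension~$3$ are dense, but cease to be so once their degree is bounded.

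\begin{cor}\label{cor:lines}
Let~$g\geq2$, and let~$W$ be an irreducible subvariety of the bundle of lines in~$\Lie A$ over~$\cA_g$, with Hodge generic image of positive dimension. The tangent lines of elliptic curves of type~$B$ are Zariski dense in~$W$ if and only if~$\dim W\geq2g-1$.
\end{cor}

We use positivity in~\eqref{positive} and abelian varieties in an essential way. We do not know how to remove either assumption from case~(i).

\subsection{History of the problem}
Conjecture~\ref{APZ} goes back to questions of Andr\'e, Pink and Zannier; see~\cite[\S1.2]{RY1}. Orr~\cite{Orr} treated isogeny classes on curves in~$\cA_g$ by the Pila-Zannier method. After~\cite{RY1,RY2}, Richard and Yafaev allowed the centre of the Mumford-Tate group to vary (``hybrid orbits'',~\cite{RY3}), and Richard~\cite{Ric} treated universal abelian varieties. In all these works the whole adjoint Hodge structure of the point of~$S$ is prescribed. Curves in~$\cA_2$ and CM elliptic factors were studied by Daw and Orr~\cite{DO} under a boundary condition, which is removed in~\cite{OAI} by a method different from ours.

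The Zilber-Pink conjecture implies Conjecture~\ref{APZ} and the non-density in Corollary~\ref{cor:factor}(1). The article~\cite{ADEF} cites a preprint of OpenAI dated 11 December 2026, entitled \emph{Effective Zilber-Pink for mixed Shimura varieties}. We have not seen that text and do not use it. We know of no way to deduce Theorem~\ref{main} from the Zilber-Pink conjecture, since~$F$ is in general not a mixed Shimura variety. The same holds for Corollaries~\ref{cor:forms}, \ref{cor:factor}(2) and~\ref{cor:lines}. In the last one, for example, the image of~$W$ may have any dimension from~$g$ to~$2g-2$. The underlying intersections in~$\cA_g$ are then typical and dense, while the tangent lines are not dense in~$W$.

The shape of Theorem~\ref{main} and the plan of its proof are modelled on the relative Manin-Mumford theorem of Gao and Habegger~\cite{GH}. Propositions~\ref{prop:ineq} and~\ref{prop:rank} are counterparts of the height inequality of~\cite{DGH} and of the rank formula of~\cite{Gao}.

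\subsection{Main technical result}
Fix a model of~$S$ over a number field. For~$s\in S(\Qb)$, let~$d(s)$ be its degree, and~$h(s)\geq1$ its logarithmic height for an ample line bundle on the Baily-Borel compactification.

\begin{theorem}\label{height}
Assume that~$(G,X)$ and~$(M_0,X_0)$ are of abelian type, that~$(x_0,T_0)$ and the irreducible variety~$W\subseteq F$ are defined over~$\Qb$, and that~$\rk W=\dim W$. Then there is a dense open~$W'\subseteq W$ such that, for every~$\epsilon>0$,
\[
h(s)\ll_\epsilon d(s)^\epsilon
\]
whenever~$s$ is the image of a point of~$W'(\Qb)$ in the extended Hecke orbit.
\end{theorem}

\subsection{Outline of the strategy}
There is a natural metrised line bundle on~$F$. By~\eqref{positive} its curvature is semipositive, and its null directions are the fibres of~$\beta$. It is therefore big on~$W$ when~$\rk W=\dim W$, and its height dominates~$h(s)$. On the other hand, a flag in the extended orbit is built by means of Hodge classes from a fixed abelian variety and from a CM abelian variety. This bounds its height by~$(d(s)h(s))^\epsilon$, and Theorem~\ref{height} follows.

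Galois orbits are then large compared with the Hodge classes which define the points. The Pila-Wilkie theorem produces arcs in~$W$ along which~$\xi$ moves on an algebraic curve. The Ax-Schanuel theorem excludes such arcs in a minimal counterexample.

\subsection{}
The bundles and orbits are defined in Section~\ref{sec:orbits}. Section~\ref{sec:hodge} bounds Hodge classes. The upper and lower bounds for the height of a flag occupy Sections~\ref{sec:small} and~\ref{sec:big}. Section~\ref{sec:ax} contains the functional transcendence, and Section~\ref{sec:proof} the proofs of Theorem~\ref{main} and its corollaries.

\section{Flag bundles and extended Hecke orbits}\label{sec:orbits}

This section gives the algebraic description of~$F$, defines the orbits, and records their functoriality.

\subsection{The standard principal bundle}\label{sec:P}
Let~$\check X$ be the compact dual of~$X$. The quotient~$\cP=\Gamma\backslash(X\times G(\CC))$ is an algebraic $G$-torsor over~$S$. It has a regular flat connection, whose leaves are the images of the sets~$X\times\{g\}$. The torsor, its connection and the map~$[x,g]\mapsto g^{-1}x\in\check X$ have canonical models, compatible with Hecke operators and with morphisms of Shimura data~\cite[III, \S\S3--4]{Mil}. The same holds for Mumford-Tate subdata of adjoint data. For data of Hodge type, these models come from de Rham cohomology.

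\subsection{Flag bundles}\label{sec:flag}
We omit~$x_*$ from the notation, and use subscripts for the eigenvalues of~$\operatorname{ad}\xi_*$. Let~$R\leq G_\CC$ be the parabolic subgroup with Lie algebra~$\fp^-\oplus\fk_{\geq0}$, and let~$\check Y=G_\CC/R$, with base point~$y_*$. The group~$G(\RR)^+$ is transitive on the inverse image of~$X$ under~$\check Y\to\check X$, and~$y_*$ has the same stabiliser as~$(x_*,\xi_*)$. We identify~$Y$ with this open subset of~$\check Y$, and write~$\pi:Y\to F$ for the quotient map.

Then~$F$ is a closed subvariety of~$\cP\times^G\check Y$. For~$e=[x,g]$ and~$w=\pi(y)$ with~$y$ above~$x$, we put~$e^{-1}w=g^{-1}y$. This defines a morphism~$\cP\times_SF\to\check Y$ over~$\Qb$. Note that~$\exp(\fp^-_x)$ acts trivially on the fibre of~$Y$ above~$x$.

Let~$Z\leq G_\CC$ be the centraliser of~$\xi_*$, and~$\cO=G(\CC)\cdot\xi_*$ its complex conjugacy class. For~$\xi=g\cdot\xi_*\in\cO$ we define
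\[
\Lambda_\xi=gZ\cdot y_*\subseteq\check Y.
\]
This is a $G$-equivariant algebraic family, defined over~$\Qb$.

\begin{lem}\label{lem:leaf}
The variety~$\Lambda_\xi$ is closed of codimension~$n$ in~$\check Y$, and embeds in~$\check X$. The fibre of~$\beta$ above~$\xi$ is an open subset of~$\Lambda_\xi$.
\end{lem}
\begin{proof}
We may assume~$\xi=\xi_*$. The stabilisers of~$y_*$ and of~$x_*$ in~$Z$ both equal the parabolic subgroup with Lie algebra~$\fp^-_0\oplus\fk_0$. Hence~$\Lambda_\xi$ is projective and embeds in~$\check X$. The tangent spaces of~$\check Y$ and~$\Lambda_\xi$ at~$y_*$ are~$\fp^+\oplus\fk_{<0}$ and~$\fp^+_0$. Complex conjugation exchanges~$\fp^+$ and~$\fp^-$ and changes the signs of the eigenvalues, so the codimension is~$\frac12\dim\fg_\CC/\fg_0=n$. The fibre of~$\beta$ is the orbit of~$y_*$ under~$Z\cap G(\RR)^+$, and has real codimension~$2n$.
\end{proof}

\subsection{The orbits}
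For~$x\in X$, let~$\fm_x$ be the Lie algebra of the Mumford-Tate group~$\MT(x)$. Its $\QQ$-simple ideals are pairwise non-isomorphic as representations of~$\MT(x)$, hence as Hodge structures. A Lie algebra automorphism of one of them which preserves the Hodge structure commutes with the adjoint action, hence is trivial. We write
\[
\fm_x=\fz_x\oplus\fn_x\oplus\ff_x.
\]
Here~$\fz_x$ is the centre, $\ff_x$ is the sum of the simple ideals which are isomorphic, as Lie algebras with Hodge structure, to an ideal of~$\fm_0=\Lie M_0$, and~$\fn_x$ is the sum of the others. There is a unique surjection~$\phi_x:\fm_0\to\ff_x$ of Lie algebras with Hodge structure. The same observations applied to the pair~$(x,x_0)$ give
\begin{equation}\label{graph}
\Lie\MT(x,x_0)^{der}=(\fn_x\times0)\oplus\{(\phi_x(a),a):a\in\fm_0^{der}\}.
\end{equation}

With~$\ft_0=\Lie T_0$, put~$\fj_x=(\fz_x\oplus\fn_x)_\CC\oplus\phi_x(\ft_0)$. Let~$\fc_x$ be the centraliser of~$\fj_x$ in~$\fg_\CC$, and let~$\fa_x$ be the centre of~$\fc_x$. As~$\fc_x$ is the centraliser of a reductive group, $\fa_x$ is the Lie algebra of a torus, and~$\fa_x\cap\cO$ is finite. As~$\fj_x$ contains a Cartan subalgebra of~$\fm_{x,\CC}$, the whole centre of~$\MT(x)$ acts trivially on~$\fc_x$.

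\begin{defini}\label{def:orbit}
Consider points~$y\in Y$, and denote by~$x\in X$ the image of~$y$.
\begin{enumerate}
\item The \emph{extended Hecke orbit} of~$(x_0,T_0)$ is the set of~$\pi(y)$ such that~$y\in\Lambda_\xi$ for some~$\xi\in\fa_x\cap\cO$.
\item For~$\xi_0\in\ft_0$, the \emph{generalised Hecke orbit} of~$(x_0,\xi_0)$ is the set of~$\pi(y)$ such that, for some $\QQ$-morphism~$\phi:M_0\to G$, we have~$x=\phi\circ x_0$, $d\phi(\xi_0)\in\cO$ and~$y\in\Lambda_{d\phi(\xi_0)}$.
\end{enumerate}
\end{defini}

In~(2) the algebra~$\fj_x=d\phi(\ft_0)$ is abelian, hence lies in~$\fa_x$. So the second set is contained in the first.

\subsection{Functoriality}\label{sec:funct}
\subsubsection{}\label{sec:levi}
The extended orbit only depends on the image of~$(x_0,T_0)$ in the adjoint datum. When dealing with it we assume that~$M_0$ is adjoint, and write~$S_0$, $\cP_0$ and~$s_0$ for the Shimura variety, its principal bundle and the image of~$x_0$. We say that~$(x_0,T_0)$ is \emph{defined over~$\Qb$} if there is~$[x_0,u]\in\cP_0(\Qb)$ such that~$u^{-1}T_0u$ is defined over~$\Qb$.

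Conjugating~$T_0$ by an element of~$\exp(\fp^-_{x_0})$ conjugates~$\fa_x$ by an element of~$\exp(\fp^-_x)$, and so does not change the orbit. In this way one can arrange that~$\mu_{x_0}\in\ft_0$. Then~$\mu_x\in\fj_x$ and~$\fc_x\subseteq\fk_x$. If moreover~$\fn_x=0$, then~$\mu_x\in\fa_x$. Thus, in example~(A), the extended orbit contains the hybrid orbit~$\{\fn_x=0\}$ of~\cite{RY3}.

\subsubsection{}\label{sec:products}
Our statements are unaffected by a change of level. Let~$G_1,\ldots,G_f$ be the $\QQ$-simple factors of~$G$. When~$\Gamma$ is a product, so are~$S$, $F$, $\cP$ and~$\Lambda_\xi$. For~$I\subseteq\{1,\ldots,f\}$, with complement~$I^c$, we use the subscript~$I$ for the objects attached to~$G_I=\prod_{i\in I}G_i$. Thus~$n=n_I+n_{I^c}$. We write~$W_I$ for the closure of the image of~$W$ in~$F_I$; it is generic if~$W$ is.

The projection of~$\fj_x$ to~$\fg_{I,\CC}$ is~$\fj_{x_I}$. Hence~$\fa_x=\fa_{x_I}\oplus\fa_{x_{I^c}}$, and both kinds of orbit in~$F$ project into the corresponding orbit in~$F_I$.

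\section{Bounds for Hodge classes}\label{sec:hodge}

In this section~$A$ is a principally polarised abelian variety of dimension~$g$ over a number field~$K\subset\CC$. We assume that its $15$-torsion is rational, so that~$A$ is semistable. With~$h_F$ the Faltings height, we put
\[
\Delta=2[K:\QQ]\max\{1,h_F(A)\}.
\]
We write~$H_\ZZ=H_1(A(\CC),\ZZ)$, $H=H_\ZZ\otimes\QQ$ and~$H^{(a,b)}=H^{\otimes a}\otimes(H^\vee)^{\otimes b}$, with their Hodge norms. Let~$M\leq GL(H)$ be the Mumford-Tate group and~$\fm$ its Lie algebra.

Hodge classes on~$A$ are absolute Hodge~\cite{Del82}. The Galois group of~$K$ acts on those in~$H_\ZZ^{(k,k)}$ through a finite group which is trivial modulo~$3$, hence trivially. In particular its image~$U_p$ in~$GL(H_\ZZ\otimes\ZZ_p)$ lies in~$M(\QQ_p)$.

\begin{lem}\label{lem:finite}
For given~$g$, the groups~$M_\CC$ fall into finitely many conjugacy classes of subgroups of~$GL_{2g}(\CC)$.
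\end{lem}
\begin{proof}
There are finitely many possibilities for the semisimple group~$M_\CC^{der}$ together with its action on the $M$-isotypic components~$H_i$ of~$H_\CC$. The centre of~$\fm_\CC$ acts by scalars on the~$H_i$. It is spanned by the Galois conjugates of the central part of the Hodge cocharacter. These are permutations of the vector~$(\dim H_i^{-1,0}/\dim H_i)_i$, which takes finitely many values.
\end{proof}

\subsection{Betti realisation}
We call a quantity \emph{controlled} if it is at most~$\Delta^\kappa$, where~$\kappa$ depends only on~$g$ and on the type of the tensors considered. A rational subspace is \emph{controlled} if it is spanned by integral tensors of controlled norm. We use three known estimates.
\begin{enumerate}
\item[(E1)] The inverse of the least norm of a non-zero vector of~$H_\ZZ$ is controlled~\cite{Aut}.
\item[(E2)] The subspace~$\End(A)\otimes\QQ$ of~$\End(H)$ is controlled~\cite{MW,GR23}.
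\item[(E3)] If~$A'$ is $K$-isogenous to~$A^{2g}$, there is a $K$-isogeny~$A^{2g}\to A'$ of controlled degree~\cite[Th.~1.4]{GR14}.
\end{enumerate}
By~(E1), the Gram matrix of a reduced basis of the unimodular lattice~$H_\ZZ$ has controlled entries, and so has its inverse. By Cramer's rule in this basis, subspaces obtained from controlled ones by a bounded number of operations of linear algebra are controlled.

\begin{proposition}\label{prop:betti}
The subspace~$\fm\subseteq\End(H)$ is controlled. So is the space of Hodge classes in~$H^{(k,k)}$, for each~$k$.
\end{proposition}
\begin{proof}
The Hodge classes are the tensors killed by~$\fm$, so it is enough to treat~$\fm$. Let~$D\supseteq\fm$ be the commutant of~$\End(A)$ in~$\End(H)$, and~$D_\ZZ=D\cap\End(H_\ZZ)$. Both~$D_\RR$ and~$\fm_\RR$ are stable under adjunction for the Hodge metric, so the form~$\tr(ab)$ is non-degenerate on them. By~(E2), the space~$D$ is controlled, and so is the absolute discriminant~$\delta$ of this form on~$D_\ZZ$.

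We first find a controlled integer~$m\geq1$ such that
\begin{equation}\label{order}
mD_\ZZ\subseteq\ZZ_p[U_p]\quad\text{for every prime }p.
\end{equation}
This is Tate's lattice argument, in the quantitative form due to Masser and W\"ustholz (compare~\cite{GR23}). By~\cite{Fal}, the ring~$\ZZ_p[U_p]$ has finite index in~$D_\ZZ\otimes\ZZ_p$. Given a finite set of primes, let~$\mathcal R\subseteq D_\ZZ$ be the lattice which agrees with~$\ZZ_p[U_p]$ at these primes and with~$D_\ZZ$ at the others. Under left multiplication, $\End(H_\ZZ)$ is the homology of~$A^{2g}$. The lattice~$\mathcal R\oplus(D^\perp\cap\End(H_\ZZ))$ is Galois stable, so it is the homology of some~$A'$ as in~(E3).

Take an isogeny~$A^{2g}\to A'$ of controlled degree~$m$. It commutes with~$D$, so its image in homology is a $D_\ZZ$-module. This image contains~$m\cdot1$, and hence~$mD_\ZZ\subseteq\mathcal R$. The bound on~$m$ is independent of the finite set of primes, so one value of~$m$ satisfies~\eqref{order}.

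Let~$\Pi$ be the projector of~$\End(H)$ onto~$\fm$ which is orthogonal for the trace form. By Lemma~\ref{lem:finite}, the group~$M$ is geometrically conjugate to one of finitely many split reductive groups~$M_j$, each with a Chevalley model acting on~$\ZZ^{2g}$. Let~$c$ be a common denominator of their projectors~$\Pi_j$. A compact subgroup of~$M_j(\Qb_p)$ can be conjugated within~$M_j(\Qb_p)$ into~$M_j(\ol\ZZ_p)$~\cite[Th.~4.8]{BHKT}. For~$u,u'\in U_p$, it follows that~$\tr(\Pi(u)u')=\tr(\Pi_j(v)v')$ with integral matrices~$v,v'$. This number thus lies in~$c^{-1}\ZZ_p$.

By~\eqref{order} we get~$cm^2\tr(\Pi(a)b)\in\ZZ$ for~$a,b\in D_\ZZ$, and so~$cm^2\delta\,\Pi(D_\ZZ)\subseteq D_\ZZ$. Finally~$\Pi$ is also orthogonal for the Hodge metric, and does not increase norms. Hence~$\fm=\Pi(D)$ is controlled.
\end{proof}

\subsection{De Rham realisation}
Let~$\cE=\cE(A)=\Lie A\oplus(\Lie A)^\vee$ be the graded de Rham homology of~$A$. At a finite place, we give it the norm defined by the N\'eron model. At an infinite place, the Hodge decomposition identifies it with complex homology, and we give it the Hodge norm. In particular~$\cE\otimes_K\CC=H_\CC$. For a tensor~$t$ on~$\cE$ defined over a finite extension~$K'$, we put
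\[
\size(t)=\sum_v\frac{[K'_v:\QQ_v]}{[K':\QQ]}\log^+\|t\|_v.
\]
The size of a scalar is its Weil height. For~$t\neq0$, the same sum with~$\log$ in place of~$\log^+$ is the \emph{height of the line} spanned by~$t$. It is at most~$\size(t)$.

The comparison with Hodge-Tate lattices in the next proof is inspired by~\cite{PST}.

\begin{proposition}\label{prop:derham}
An integral Hodge class~$t\in H_\ZZ^{(k,k)}$ belongs to~$\cE^{(k,k)}$, and
\[
\size(t)\leq\log^+\|t\|+O_k(\log\Delta).
\]
\end{proposition}
\begin{proof}
The class~$t$ is absolute Hodge and Galois invariant, so its de Rham component is defined over~$K$. Its graded part is~$t$, viewed in~$\cE^{(k,k)}\otimes\CC$. Regard~$t$ as an endomorphism of~$H^{\otimes k}$, with adjoint~$t^\dagger$ for the polarisation. Its conjugates are Hodge classes, so at every infinite place its squared norm is the rational number~$\tr(tt^\dagger)$.

Let~$v$ lie above~$p$, and consider the Hodge-Tate sequence
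\[
0\to\Lie A\otimes\CC_p(1)\to H\otimes\CC_p\xrightarrow{\ \alpha\ }(\Lie A)^\vee\otimes\CC_p\to0.
\]
The map~$\alpha$ sends~$H_\ZZ\otimes\cO_{\CC_p}$ into the N\'eron lattice, with cokernel killed by~$p^{2/(p-1)}$. This is~\cite[Th.~II.1.1]{Far} for $p$-divisible groups. It applies here because~$\alpha$ factors through the surjection of~$T_pA$ onto the Tate module of the Cartier dual of the $p$-divisible group of the Raynaud extension of~$A^\vee$. The first map of the sequence is dual to~$\alpha$. Hence, on both graded pieces, the norm induced by~$H_\ZZ\otimes\cO_{\CC_p}$ and the N\'eron norm differ by a factor at most~$p^{2/(p-1)}$.

The $p$-adic comparison isomorphism induces these maps on graded pieces, up to sign. By~\cite[Th.~0.3]{Bla} it matches the \'etale and de Rham components of~$t$. The \'etale component is integral, so
\[
\|t\|_v\leq p^{4k/(p-1)}.
\]
If~$t\neq0$, then~$\|t\|_v$ is an integral power of~$p^{1/e_v}$, where the ramification index~$e_v$ is at most~$[K:\QQ]$. Therefore~$\|t\|_v\leq1$ as soon as~$p-1>4k[K:\QQ]$. The remaining primes contribute at most~$4k\sum\log p/(p-1)\ll_k\log\Delta$.
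\end{proof}

\subsection{Norms in families}\label{sec:models}
Let~$V$ be an irreducible variety over~$\Qb$ with a principally polarised abelian scheme. Replace~$V$ by a suitable finite cover of a dense open subset. By Gabber's lemma~\cite{Del85}, there is a smooth projective compactification~$\ol V$, with normal crossings boundary, having a projective integral model over which the family extends to a semi-abelian scheme. Thus~$\cE$ extends to a vector bundle~$\ol\cE$, and its norms at finite places come from this model.

At an infinite place, let~$\lambda\geq0$ be a Weil function of the boundary. The Hodge metric has logarithmic singularities~\cite{Mum}: for a smooth metric~$\|\cdot\|'$ on~$\ol\cE$,
\begin{equation}\label{loglog}
\bigl|\log\|\cdot\|-\log\|\cdot\|'\bigr|\ll\log(2+\lambda).
\end{equation}

\begin{lem}\label{lem:basis}
The space~$\cE(A)\otimes\Qb$ has a basis of vectors of size~$\ll_g\max\{1,h_F(A)\}$.
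\end{lem}
\begin{proof}
By noetherian induction, it is enough to prove this on a dense open subset of each irreducible subvariety~$V$ of the moduli space of level~$15$. Take a model as above, an ample height~$h_{\ol V}\geq1$, and a basis of rational sections of~$\ol\cE$. By~\eqref{loglog}, the functions~$\log^+\|\cdot\|_v$ of these sections are bounded by Weil functions of a fixed effective divisor. Off this divisor their sizes are~$\ll h_{\ol V}$. The Hodge line bundle is big on~$\ol V$, so Faltings' comparison of heights~\cite{Fal} gives~$h_{\ol V}\ll\max\{1,h_F\}$ on a dense open subset.
\end{proof}

\section{Heights of flags in an extended Hecke orbit}\label{sec:small}

In this section and the next, the data are of abelian type and~$(x_0,T_0)$ is defined over~$\Qb$. Our aim here is the upper bound of Theorem~\ref{th:small}.

\subsection{The height of a flag}\label{sec:setting}
Choose a datum of Hodge type with adjoint group~$G$ and the same connected domain~$X$~\cite[\S2.3]{Del79}. By Zarhin's trick, we may assume that its symplectic representation~$H$ has a self-dual lattice. After a change of level, $S$ carries a principally polarised abelian scheme~$(A_x)$ with level~$15$ structure, and~$\fg\subseteq\End(H)$. Likewise~$x_0$ gives a principally polarised abelian variety~$B$ over~$\Qb$ with~$\Lie\MT(B)^{der}=\fm_0$.

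We arrange that~$\mu_{x_0}\in\ft_0$ as in~\S\ref{sec:levi}. This replaces~$\ft_0$ by its graded part, which is a subspace of~$\End\cE(B)$ defined over~$\Qb$.

Multiplying~$\xi_*$ by a positive integer, we assume that its eigenvalues on~$H_\CC$ are integers. For each integer~$\nu$, the sum of the eigenspaces with eigenvalue~$\geq\nu$ is an $R$-stable subspace of the graded space of~$H_\CC$. It defines a subbundle~$\cE_{\geq\nu}$ of the pull-back of~$\cE$ to~$F$, and these subbundles embed~$F$ in a flag bundle of~$\cE$. Suppose that~$y$ lies above~$x$ and belongs to~$\Lambda_\xi$ with~$\xi\in\fk_x$. Then the fibre of~$\cE_{\geq\nu}$ at~$y$ is the sum of the eigenspaces of~$\xi$ with eigenvalue~$\geq\nu$.

Let~$\nu$ range over the integers with~$0\neq\cE_{\geq\nu}\neq\cE$. We put
\[
\cL=\bigotimes_\nu(\det\cE_{\geq\nu})^{-1},
\]
and for~$w\in F(\Qb)$ we let~$\hat h(w)$ be the sum of the heights of the lines~$\det\cE_{\geq\nu,w}$.

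\begin{theorem}\label{th:small}
Let~$w$ be a point of the extended Hecke orbit whose image~$s\in S$ is algebraic. Then~$w$ is algebraic, and for every~$\epsilon>0$ there is~$c_\epsilon$, independent of~$w$, such that
\[
\hat h(w)\leq c_\epsilon\,(d(s)h(s))^\epsilon.
\]
\end{theorem}

Let~$x\in X$ lie above~$s$, and put~$\Delta=2d(s)h(s)$. By~\cite{Fal} we have~$h(s)\asymp\max\{1,h_F(A_x)\}$, so this agrees, up to bounded factors, with the~$\Delta$ of Section~\ref{sec:hodge} for~$A_x\times B$. From now on constants may depend on the fixed data, but not on~$x$. An algebraic tensor of bounded type, depending on~$x$, is called \emph{small} if its size is~$\ll_\epsilon\Delta^\epsilon$ for every~$\epsilon>0$.

Smallness is preserved by a bounded number of sums, tensor products, permutations and contractions. Inverses of non-zero small scalars are small, and so are the roots of monic polynomials of bounded degree with small coefficients. Integral Hodge classes of controlled norm are small, by Proposition~\ref{prop:derham}.

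\subsection{An auxiliary CM abelian variety}

\begin{lem}\label{lem:cm}
There is a principally polarised CM abelian variety~$C$ of bounded dimension, defined over a number field of controlled degree, such that~$\max\{1,h_F(C)\}\ll_\epsilon\Delta^\epsilon$ and such that
\[
N:=\ker\bigl(\MT(A_x\times B\times C)\to\MT(B\times C)\bigr)
\]
has Lie algebra~$\fn_x$.
\end{lem}
\begin{proof}
Let~$L$ be generated by~$\sqrt{-1}$ and by the eigenvalues of the central endomorphisms of~$A_x\times B$. It is a Galois CM field of bounded degree. By~(E2) it is generated by algebraic integers whose conjugates are controlled, so its discriminant is controlled.

For each CM type~$\Phi$ of~$L$, choose an abelian variety~$A_\Phi$ of type~$\Phi$ with multiplication by~$\cO_L$. Let~$C=\prod_\Phi(A_\Phi\times A_\Phi^\vee)^4$, with Zarhin's principal polarisation. By the theory of complex multiplication, $C$ has a field of definition whose degree is polynomial in the class number of~$L$. The averaged Colmez formula~\cite{AGHM,YZ} and Bost's lower bound give~$h_F(A_\Phi)\ll_\epsilon|\operatorname{disc}L|^\epsilon$; see~\cite[\S3]{Tsi}.

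Let~$M'=\MT(A_x\times B)$. The torus~$M'/M'^{der}$ is split by~$L$, hence is a quotient of the Serre group of~$L$. The characters of the Serre group are generated by the CM types. So the representations of~$M'/M'^{der}$, as Hodge structures, lie in the tannakian category generated by~$H_1(C)$. It follows that~$N$ is the kernel of the action of~$M'^{der}$ on~$H_1(B)$. We conclude by~\eqref{graph}.
\end{proof}

Let~$\mathbb I^{(a,b)}$ be the space of $N$-invariants in~$H_\CC^{(a,b)}=\cE(A_x)_\CC^{(a,b)}$.

\begin{proposition}\label{prop:inv}
For fixed~$(a,b)$, the space~$\mathbb I^{(a,b)}$ has a basis of small tensors. The coordinates of a small element in such a basis are small.
\end{proposition}
\begin{proof}
The $N$-invariants form a representation of the reductive group~$\MT(B\times C)$, which acts faithfully on~$H'=H_1(B\times C,\QQ)$. They are therefore spanned by the images of the morphisms of Hodge structures~$H'^{(a',b')}\to H^{(a,b)}$. By Lemma~\ref{lem:finite}, bounded values of~$a'$ and~$b'$ suffice.

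These morphisms are Hodge classes on~$A_x\times B\times C$. By Propositions~\ref{prop:betti} and~\ref{prop:derham}, they are spanned by small ones. The space~$\cE(B\times C)$ has a small basis, by Lemmas~\ref{lem:basis} and~\ref{lem:cm}. This gives a small generating set, from which we extract a basis.

As~$N$ is reductive, contraction is a perfect pairing between~$\mathbb I^{(a,b)}$ and~$\mathbb I^{(b,a)}$. The last assertion follows by pairing with a small basis of~$\mathbb I^{(b,a)}$ and applying Cramer's rule.
\end{proof}

\subsection{Proof of Theorem~\ref{th:small}}
Write~$w=\pi(y)$ with~$y\in\Lambda_\xi$ above~$x$ and~$\xi\in\fa_x$. The group~$N$ is normal in a connected reductive group, so it is generated by~$N^0$ and by central elements. Hence it fixes~$\fc_x$. Thus~$\fc_x$ consists of the elements of~$\mathbb I^{(1,1)}$ which lie in~$\fg_\CC$, commute with the centre of~$\Lie\MT(A_x)$, and commute with~$\phi_x(\ft_0)$.

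These conditions are given by small $N$-invariant tensors. Indeed, the orthogonal projector onto~$\fg$ is a Hodge class of bounded norm and denominator. The centre of~$\Lie\MT(A_x)$ is a controlled space of Hodge classes. By~\eqref{graph} and Proposition~\ref{prop:betti}, the graph of~$\phi_x$ is controlled, so~$\phi_x$, extended by zero on the orthogonal of~$\fm_0$, is small. Finally~$\ft_0$ has a fixed algebraic basis.

By Proposition~\ref{prop:inv}, in a small basis of~$\mathbb I^{(1,1)}$ the subspace~$\fc_x$ is cut out by linear equations with small coefficients. So it has a small basis. For the same reason, its centre~$\fa_x$ has a small basis.

The elements of this last basis are commuting semisimple endomorphisms of~$\cE(A_x)$. Their eigenvalues are small, and by Lagrange interpolation so are the projectors onto their joint eigenspaces. Since~$\xi\in\fa_x$, each~$\cE_{\geq\nu,w}$ is the image of a sum~$q$ of such projectors. In particular~$w$ is algebraic, and~$q$ is small and commutes with~$N$.

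Let~$r$ be the rank of~$q$, and let~$m=[N:N^0]$, which is bounded by Lemma~\ref{lem:finite}. As~$N^0$ is semisimple, the line~$(\det\cE_{\geq\nu,w})^{\otimes m}$ lies in~$\mathbb I^{(rm,0)}$. It is the image of this space under the small operator~$(\mathrm{Alt}\circ q^{\otimes r})^{\otimes m}$. By Proposition~\ref{prop:inv} it contains a non-zero small vector, whose size bounds its height from above. Summing over~$\nu$ proves the theorem.\qed

\subsection{Galois invariance}

\begin{lem}\label{lem:galois}
There is a number field~$E$ such that the set of algebraic points of the extended Hecke orbit is stable under~$\Gal(\Qb/E)$.
\end{lem}
\begin{proof}
The pairs~$(\pi(y),\xi)$ with~$\xi\in\fk_x$ and~$y\in\Lambda_\xi$ form a subvariety of~$F\times_S\End\cE$ defined over~$\Qb$. Take for~$E$ a field of definition of this subvariety, of the abelian scheme, of the projector onto~$\fg$, of~$B$ and of~$\ft_0$. An element of~$\Gal(\Qb/E)$ carries the Hodge classes on~$A_x\times B$ to those on its conjugate~$A_{x'}\times B$. Inside~$\End\cE$, it therefore carries one Mumford-Tate Lie algebra to the other. By~\eqref{graph} it carries~$\fa_x$ to~$\fa_{x'}$.
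\end{proof}

\section{Height comparison on flag bundles}\label{sec:big}

We keep the setting of~\S\ref{sec:setting} and bound~$\hat h$ from below. This is where the sign condition in~\eqref{positive} is used.

\begin{lem}\label{lem:curv}
The curvature of~$\cL$ for the Hodge metric is semipositive, and its null space is the kernel of~$d\beta$.
\end{lem}
\begin{proof}
On~$Y$, the hermitian line bundle~$\cL$ is homogeneous. The stabiliser of~$y_*$ acts on its fibre by the character with differential~$a\mapsto-\tr(\xi_*a)$, the trace being taken on~$H$. By the curvature formula for homogeneous line bundles~\cite[\S4]{GS}, the hermitian form of its curvature on~$T_{y_*}Y=\fp^+\oplus\fk_{<0}$ is a positive multiple of
\[
\Theta(u,v)=\tr(\xi_*[u,\bar v])=\tr([\xi_*,u]\,\bar v).
\]
Let~$v^*$ be the adjoint of~$v$ for the Hodge metric. We have~$\bar v=v^*$ on~$\fp^+$ and~$\bar v=-v^*$ on~$\fk$. The spaces~$\fp^+_\nu$ and~$\fk_\nu$ are thus mutually orthogonal, and
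\[
\Theta(v,v)=\nu\|v\|^2\ \text{ on }\fp^+_\nu,\qquad\Theta(v,v)=-\nu\|v\|^2\ \text{ on }\fk_\nu.
\]
In the first case~$\nu\geq0$ by~\eqref{positive}, and in the second~$\nu<0$. The null space is~$\fp^+_0$, which is~$\ker d\beta$ by Lemma~\ref{lem:leaf}.
\end{proof}

\begin{proposition}\label{prop:ineq}
Let~$W\subseteq F$ be irreducible and defined over~$\Qb$, with~$\rk W=\dim W$. There is a dense open~$W'\subseteq W$ such that~$h(s)\ll\max\{1,\hat h(w)\}$ for all~$w\in W'(\Qb)$, where~$s$ is the image of~$w$.
\end{proposition}
\begin{proof}
We may assume~$\dim W>0$, and we may pass to finite covers of dense open subsets. Apply~\S\ref{sec:models} to the image~$V$ of~$W$. Let~$\ol W$ be a desingularisation of the closure of~$W$ in the flag bundle of~$\ol\cE$, on which the boundary has normal crossings. The bundle~$\cL$ extends to a line bundle~$\ol\cL$ on~$\ol W$.

Off the boundary, the local weights~$\varphi$ of the Hodge metric of~$\ol\cL$ are plurisubharmonic, by Lemma~\ref{lem:curv}. If~$f$ is a local equation of the boundary, then~\eqref{loglog} gives~$\varphi\ll\log(2+|\log|f||)$. The maximum principle for~$\varphi+\epsilon\log|f|$, with~$\epsilon\to0$, shows that~$\varphi$ is locally bounded above. So~$\varphi$ extends to a plurisubharmonic function.

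We obtain a singular metric on~$\ol\cL$ with positive curvature current. As~$\rk W=\dim W$, this current is smooth and strictly positive on a non-empty open set. A line bundle with a positive curvature current whose absolutely continuous part has non-zero top power is big~\cite[Th.~1.2]{Bou}. Hence~$\ol\cL$ is big.

Let~$h_{\ol W}\geq1$ be an ample height. By Kodaira's lemma, $h_{\ol\cL}\geq c\,h_{\ol W}-O(1)$ on a dense open subset, for some~$c>0$. By~\eqref{loglog} and the concavity of the logarithm,
\[
|\hat h-h_{\ol\cL}|\ll\log(2+h_{\ol W}).
\]
Thus~$h_{\ol W}\ll\max\{1,\hat h\}$ on a dense open subset, where also~$h(s)\ll h_{\ol W}(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{height}]
Proposition~\ref{prop:ineq} and Theorem~\ref{th:small} give~$h(s)\ll_\epsilon(d(s)h(s))^\epsilon$ for every~$\epsilon>0$. This is equivalent to the assertion.
\end{proof}

\section{Functional transcendence}\label{sec:ax}

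In this section the Shimura data are arbitrary and~$\Gamma$ is a product. We compute~$\rk W$, and then exclude the arcs which will arise in Section~\ref{sec:proof}.

\subsection{The Ax-Schanuel theorem}
For a holomorphic germ~$e$ with values in a variety, $\CC(e)$ denotes the field generated by its coordinates.

\begin{theorem}[{\cite{BCFN}, \cite[Th.~1.1]{BT}}]\label{AS}
Let~$e$ be a holomorphic germ with values in a leaf of~$\cP$, whose projection~$s$ to~$S$ has generic rank~$r$. Let~$G_s$ be the connected algebraic monodromy group of the Zariski closure of the image of~$s$. Then~$\trdeg_\CC\CC(e)\geq r+\dim G_s$.
\end{theorem}

Suppose that the image of~$s$ lies in no proper special subvariety. Then~$G_s$ is normal in~$G$ by~\cite{And}. By the theorem of the fixed part, $G_s=G_I$, where~$I$ is the set of indices~$i$ such that~$s_i$ is not constant.

Suppose moreover that~$w$ is a germ in~$F$ above~$s$, that~$\xi$ is a germ in~$\cO$, and that~$e^{-1}w\in\Lambda_\xi$. Let~$\mathbb K\supseteq\CC(\xi)$ be a field of germs. The component~$e_{I^c}$ is constant. As~$\Lambda_{\xi_{I^c}}$ embeds in~$\check X_{I^c}$, the component~$w_{I^c}$ is defined over~$\mathbb K$. Given~$w$ and~$\xi$, the component~$e_I$ lies in a subvariety of codimension~$n_I$ of a $G_I$-torsor. Hence
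\begin{equation}\label{count}
\trdeg_{\mathbb K}\mathbb K(e)\leq\trdeg_{\mathbb K(w_{I^c})}\mathbb K(w)+\dim G_I-n_I.
\end{equation}

\subsection{The rank of the Betti map}
Let~$W\subseteq F$ be generic and irreducible, and let~$V$ be the closure of its image in~$S$. We fix a smooth dense open subset~$W^\circ\subseteq W$ such that, for each~$I$, all non-empty fibres of~$W^\circ\to F_{I^c}$ have dimension~$f_I:=\dim W-\dim W_{I^c}$.

\begin{proposition}\label{prop:rank}
We have~$\rk W=\min_I\,(n_I+\dim W_{I^c})$.
\end{proposition}
\begin{proof}
The inequality~$\leq$ is clear. Choose a point of~$\pi^{-1}(W^\circ)$ where~$d\beta$ has maximal rank and whose image in~$S$ is Hodge generic. By Lemma~\ref{lem:leaf}, the fibre of~$\beta$ through this point is a complex submanifold of~$\pi^{-1}(W^\circ)$, of dimension~$r=\dim W-\rk W$, which embeds in~$X$. Apply Theorem~\ref{AS} and~\eqref{count} to this germ, with~$e=[x,1]$ and~$\mathbb K=\CC$. We get~$r\leq f_I-n_I$ for some~$I$, which is the reverse inequality.
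\end{proof}

We call~$W$ \emph{deficient} if~$G\neq1$ and~$f_I<n_I$ for every non-empty~$I$. Then~$\rk W=\dim W<n$.

\subsection{Arcs in a deficient subvariety}
By an \emph{arc} we mean a holomorphic germ~$(y(z),\xi(z))\in Y\times\cO$ at~$0\in\CC$ such that~$y(z)\in\Lambda_{\xi(z)}$, and whose image~$s(z)$ in~$S$ is not constant. We write~$w(z)=\pi(y(z))$ and call~$s(0)$ the \emph{origin}. We fix an integer~$D$ and consider two classes of arcs.

\smallskip
\emph{Class}~(a). We require that~$w(z)\in W^\circ$ and that~$\xi(z)$ lies on an algebraic curve of degree at most~$D$.

\smallskip
\emph{Class}~(b). Here~$M_0$ is adjoint, and the following are fixed:
\begin{itemize}
\item a complex algebraic curve~$Q_1$, with a local parametrisation~$\tau(z)$;
\item a morphism~$p_0:Q_1\to\cP_0$, with~$p_0(\tau(z))=[x_0(z),u(z)]$ and~$x_0(0)=x_0$, and a lift~$\tilde u(z)$ of~$u(z)$ to the simply connected cover of~$M_0$;
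\item a locally closed~$\cW\subseteq F\times Q_1$, with fibre~$W^\circ$ above~$\tau(0)$, such that the fibres of each~$\cW\to F_{I^c}\times Q_1$ have dimension at most~$f_I$.
\end{itemize}
We require that~$(w(z),\tau(z))\in\cW$ and that the coordinates of~$\xi(z)$ are polynomials of degree at most~$D$ in those of~$\tilde u(z)$.

\begin{proposition}\label{prop:arcs}
Let~$W$ be generic and deficient. For either class, the origins of the arcs are not Zariski dense in~$V$.
\end{proposition}

The proof uses a compactness argument in differential fields, in the manner of~\cite{PS}.

\begin{proof}
Suppose the contrary. Let~$k\subset\CC$ be a finitely generated field over which all the varieties, morphisms and connections involved are defined, as well as the point~$s_0$. Let~$\mathbb K_0$ be~$k$ in case~(a), and the differential field generated by~$k$, $\tau$ and~$\tilde u$ in case~(b). Choose a sequence of arcs whose origins eventually leave every proper closed $k$-subvariety of~$V$. To each we attach the triple~$(w_j,e_j,\xi_j)$, where~$e_j(z)=[x_j(z),1]$.

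We may assume that the triples meet one affine chart. There are countably many differential polynomials over~$\mathbb K_0$ in its coordinates. After passing to a subsequence, each of them vanishes on the $j$-th triple either for all large~$j$ or for no large~$j$. Those of the first kind form a prime differential ideal.

By Seidenberg's theorem~\cite{Sei}, a finitely generated differential extension of~$\mathbb K_0$ embeds over~$\mathbb K_0$ in the meromorphic functions on a small disc. So the ideal has a generic zero~$(w,e,\xi)$ which is holomorphic on some disc. It satisfies every differential equation or inequation over~$\mathbb K_0$ which holds for all large~$j$.

In particular~$e$ lies in a leaf, its projection~$s$ is not constant, $e^{-1}w\in\Lambda_\xi$, and~$w\in W^\circ$, respectively~$(w,\tau)\in\cW$. Linear dependence over the constants is expressed by Wronskians. Hence any two coordinates of~$\xi$ are algebraically dependent in case~(a), and~$\xi$ is a polynomial in~$\tilde u$ in case~(b).

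Consider case~(a). A proper special subvariety of~$S$ does not contain~$V$, and neither does any of its finitely many conjugates over~$k$. So it does not contain the image of~$s$. Thus~$G_s=G_I$ with~$I\neq\emptyset$. Take~$\mathbb K=\CC(\xi)$, of transcendence degree at most~$1$. Theorem~\ref{AS} and~\eqref{count} give
\[
1+\dim G_I\leq1+f_I+\dim G_I-n_I,
\]
which contradicts deficiency.

Consider case~(b). As~$W$ is generic and~$s_0$ is Hodge generic, no proper special subvariety of~$S\times S_0$ contains~$V\times\{s_0\}$. As before, none contains the germ~$(s,s_0(z))$. Its monodromy group is therefore a product~$G_I\times G_0$, where~$I\neq\emptyset$ and~$G_0\leq M_0$ is the monodromy group of~$Q_1$.

Put~$e_0(z)=[x_0(z),1]=p_0(\tau(z))\,u(z)^{-1}$ and~$\mathbb K=\CC(\tau,\tilde u)$. This field is algebraic over~$\CC(\tau,e_0)$. Since the connection is regular, $e_0$ lies in an algebraic $G_0$-torsor over a finite cover of~$Q_1$. So~$\trdeg_\CC\mathbb K\leq1+\dim G_0$. Theorem~\ref{AS} for~$(e,e_0)$ and~\eqref{count} give
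\[
1+\dim G_I+\dim G_0\leq1+\dim G_0+f_I+\dim G_I-n_I,
\]
and we reach the same contradiction.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We argue by contradiction. Let~$W$ satisfy the assumptions of Theorem~\ref{main}, with~$\rk W<n$, and let~$\Sigma\subseteq W$ be a Zariski dense set of points of the orbit.

\subsection{Reduction steps}

\subsubsection{Reduction to a deficient subvariety}\label{sec:min}
By Proposition~\ref{prop:rank}, there is~$J$ with~$\dim W_J<n_J$. Choose~$J$ minimal; it is not empty. For non-empty~$I\subseteq J$ we have~$\dim W_{J\smallsetminus I}\geq n_{J\smallsetminus I}$, so~$W_J$ is deficient. By~\S\ref{sec:products} we may replace~$W$ by~$W_J$. \emph{We assume from now on that~$W$ is deficient.} Note that~$\dim V>0$, because points are weakly special.

\subsubsection{Reduction to algebraic points of~$S$}\label{sec:descent}
This step and the next concern case~(i). They adapt the method of~\cite{BD} for lowering the transcendence degree.

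Choose~$u_0\in M_0(\CC)$ such that~$T_*=u_0^{-1}T_0u_0$ is defined over~$\Qb$. We spread out~$W$, $W^\circ$ and the point~$[x_0,u_0]\in\cP_0$ over a smooth irreducible $\Qb$-variety~$Q$ of positive dimension. This gives a generic point~$\tau_*\in Q(\CC)$, a morphism~$p_0:Q\to\cP_0$, and a closed family~$(W_\tau)$ of constant dimension with~$W_{\tau_*}=W$. It also gives an open subfamily~$\cW$, extending~$W^\circ$, whose fibres over~$F_{I^c}\times Q$ have dimension at most~$f_I$.

Let~$w=\pi(y)\in\Sigma\cap W^\circ$, with~$y\in\Lambda_\xi$ above~$x$ and~$\xi\in\fa_x$. We also denote by~$\phi_x$ the corresponding morphism from the simply connected cover of~$M_0$ to~$G$. Put~$\xi_1=\phi_x(\tilde u_0)^{-1}\cdot\xi$. It lies in the analogue for~$T_*$ of the finite set~$\fa_x\cap\cO$, so it is algebraic.

Let~$M=\MT(x,x_0)$, with principal bundle~$\cP_M$. The kernel of~$M\to M_0$ is generated by the centre and by the connected group with Lie algebra~$\fn_x$, so it fixes~$\xi_1$. For~$e\in\cP_M$, write~$e_G$ and~$e_0$ for its images in~$\cP$ and~$\cP_0$. The conditions
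\begin{equation}\label{relation}
e_G^{-1}w'\in\Lambda_{\xi_1},\qquad e_0=p_0(\tau),\qquad w'\in W_\tau
\end{equation}
on a triple~$(w',e,\tau)$ are closed and defined over~$\Qb$. They hold for
\[
w'=w,\qquad e=[(x,x_0),(\phi_x(\tilde u_0),u_0)],\qquad\tau=\tau_*,
\]
hence on the $\Qb$-Zariski closure~$Z_w$ of this triple. In terms of lifts~$w'=\pi(y')$ and~$p_0(\tau)=[x_0',u]$ compatible with a lift of~$e$, they imply
\begin{equation}\label{moving}
y'\in\Lambda_{\phi_x(\tilde u)\cdot\xi_1}.
\end{equation}

Fix parametrised algebraic curves through~$\tau_*$ whose tangent vectors form a basis of~$T_{\tau_*}Q$. At our triple, which is a generic point, $Z_w$ is smooth and submersive over~$Q$. Suppose that the image~$s$ of~$w$ is not algebraic. Then~$Z_w\to S$ has non-zero differential there. So one of the fixed curves lifts to a germ in~$Z_w$ whose image in~$S$ is not constant.

By~\eqref{moving}, this is an arc of class~(b) with origin~$s$. The integer~$D$ is independent of~$w$, because the~$\phi_x$ lie in finitely many conjugacy classes. By Proposition~\ref{prop:arcs} such points~$s$ are not dense in~$V$. \emph{We may thus assume that~$\Sigma$ lies above~$S(\Qb)$.}

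\subsubsection{Reduction to data defined over~$\Qb$}
The variety~$V$ is now defined over~$\Qb$. We discard the simple factors of~$M_0$ on which~$\phi_x$ vanishes for all points of~$\Sigma$; this changes none of the~$\fa_x$. Each remaining component of~$s_0$ is the image of an algebraic point under the Shimura morphism attached to a quotient of some~$\MT(x)$. So~$s_0$ is algebraic.

We repeat the construction of~\S\ref{sec:descent}. Now~$p_0(\tau)=[x_0,u(\tau)]$ with~$u$ a morphism on~$Q_\CC$, and~$Z_w$ lies above a single point of the Shimura variety of~$M$. By~\eqref{relation} and~\eqref{moving}, for a Zariski dense set of~$\tau$ the variety~$\Lambda_{\phi_x(\tilde u(\tau))\cdot\xi_1}$ has a point above~$x$ whose image lies in~$W_\tau$. The fibre of~$Y$ above~$x$ is projective, so this holds for every~$\tau$.

Fix~$\tau_1\in Q(\Qb)$, and let~$T_1=u(\tau_1)T_*u(\tau_1)^{-1}$. The condition that~$T_*$ fixes~$u(\tau)^{-1}x_0\in\check X_0$ is closed and defined over~$\Qb$, so~$T_1$ preserves the Hodge filtration of~$x_0$. The pair~$(x_0,T_1)$ is defined over~$\Qb$, and its extended orbit meets~$W_{\tau_1}$ above a dense set of algebraic points of~$V$. These intersection points are algebraic by Theorem~\ref{th:small}.

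Some component of their Zariski closure dominates~$V$. It is generic, defined over~$\Qb$, and of dimension less than~$n$. We apply~\S\ref{sec:min} to it. \emph{In case~(i) we may therefore assume that~$W$, $(x_0,T_0)$ and the points of~$\Sigma$ are defined over~$\Qb$.}

\subsection{Central arguments}

\subsubsection{Galois orbits}\label{sec:lgo}
Choose a Zariski generic sequence~$(w_j)$ in~$\Sigma$, with distinct images~$s_j\in V$. We claim that there are a finitely generated field of definition~$E$ of~$W$, a fundamental set~$\mathfrak S\subset X$ which is a finite union of semialgebraic Siegel sets, a semialgebraic set~$\Xi\subseteq\RR^m\times\cO$ with finite fibres over~$\RR^m$, and a constant~$\kappa$, with the following properties.
\begin{enumerate}
\item[(G1)] The~$w_j$ are defined over~$\ol E$, and~$d_j:=[E(s_j):E]$ tends to infinity.
\item[(G2)] For large~$j$, each $E$-conjugate of~$w_j$ has a lift~$y$ above~$\mathfrak S$ such that~$y\in\Lambda_\xi$ for some~$(t,\xi)\in\Xi$, where~$t\in\QQ^m$ has multiplicative height at most~$d_j^\kappa$.
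\end{enumerate}

\begin{proof}[Proof in case~(i)]
Take~$E$ as in Lemma~\ref{lem:galois}. Since~$\rk W=\dim W$, Theorem~\ref{height} gives~$h(s_j)\ll d_j$. Northcott's theorem implies~(G1). A conjugate of~$w_j$ lies in the extended orbit and satisfies~$\Delta\ll d_j^2$. Lift it to a point~$y$ above some~$x\in\mathfrak S$.

We compare the Hodge norm at~$x$ with a fixed norm on~$H$. Write~$x=\gamma\omega a\cdot x_*$, where~$\gamma$ is rational and lies in a finite set, $\omega$ lies in a compact subset of a minimal rational parabolic subgroup, and~$a$ lies in a translate of the positive chamber. In each irreducible constituent of~$H$, the highest weight space is rational and stable under this parabolic subgroup. If~$\chi$ is its weight, we obtain a non-zero integral vector of Hodge norm~$\ll\chi(a)^{-1}$. By~(E1), $\chi(a)$ is controlled. Hence~$a$ has controlled norm, and so has~$a^{-1}$, as~$a$ is symplectic. The two norms thus differ by a controlled factor.

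By Proposition~\ref{prop:betti}, the Lie algebra of~$\MT(A_x\times B)$ has controlled height in a fixed basis. By~\eqref{graph}, the same holds for the matrix of~$\phi_x$ and for a suitable family of~$\dim G$ generators of~$\fz_x\oplus\fn_x$. Let~$t$ be the list of their coordinates.

For an arbitrary real list~$t$, form the span of these generators and of the image of~$\ft_0$, and take the centre of its centraliser in~$\fg_\CC$. Let~$\Xi$ consist of the~$(t,\xi)$ such that this centre meets~$\cO$ in a finite set containing~$\xi$. Then~(G2) follows from Definition~\ref{def:orbit}.
\end{proof}

\begin{proof}[Proof in case~(ii)]
By~\cite[Th.~2.4]{RY1}, we may shrink~$\Sigma$ so that all the morphisms~$\phi$ are geometrically conjugate. We replace~$M_0$ by its image under one of them; the hypothesis persists~\cite[\S6.3]{RY1}. Let~$E$ be a finitely generated field over which~$W$, $\xi_0$, the family~$\Lambda$, the point~$[x_0,1]$ of the principal bundle of~$M_0$ and the Galois representation~$\rho$ of~$x_0$ are defined.

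At infinite level, $\sigma\in\Gal(\ol E/E)$ moves this point of the principal bundle by the Hecke operator~$\rho(\sigma)$. By~\S\ref{sec:P}, it therefore sends the point of~$F$ attached to~$\phi$ to the point attached to~$\gamma\phi\gamma^{-1}$. Here~$\gamma\in G(\QQ)^+$ is such that~$\gamma\phi(\rho(\sigma))$ lies in the level subgroup. So the orbit is Galois stable.

Changing~$\phi$ by an element of~$\Gamma$, we may assume that~$\phi\circ x_0\in\mathfrak S$. For a suitable~$\mathfrak S$, it is proved in~\cite[\S\S1.3, 7.2.3]{RY1} that the height of the matrix of~$d\phi$ is then polynomially bounded in terms of the degree over~$E$ of the corresponding point of~$S$. This gives~(G1) and~(G2), with~$t=d\phi$ and~$\Xi$ defined by~$\xi=t(\xi_0)$.
\end{proof}

The closure of the $\ol E$-points of a proper closed subset of~$W$ is contained in a proper closed $E$-subvariety. Hence any given dense open subset of~$W$ contains all the conjugates of~$w_j$ for large~$j$.

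\subsubsection{O-minimality}
Apply Proposition~\ref{prop:arcs} to the arcs of class~(a) with~$\xi$ constant. As~$\Lambda_\xi$ embeds in~$\check X$, we can shrink~$W^\circ$ so that~$\Lambda_\xi\cap\pi^{-1}(W^\circ)$ is discrete for every~$\xi\in\cO$.

The map~$\mathfrak S\to S$ is definable in~$\RR_{an,\exp}$~\cite{KUY}, and so is the flat section~$x\mapsto[x,1]$ of~$\cP$ over~$\mathfrak S$~\cite{BM}. Hence~$\pi$ is definable above~$\mathfrak S$. The set
\[
\{(t,\xi,y):(t,\xi)\in\Xi,\ y\in\Lambda_\xi\text{ lies above }\mathfrak S,\ \pi(y)\in W^\circ\}
\]
is thus definable, with finite fibres over~$\RR^m$. By cell decomposition, it is a finite union of graphs of continuous definable maps~$t\mapsto(\xi(t),y(t))$, on sets~$Z_1,\ldots,Z_l\subseteq\RR^m$. We write~$s(t)\in V$ for the image of~$y(t)$.

\subsubsection{The Pila-Wilkie theorem}
We use the following form of this theorem~\cite[\S3]{Pil}. Given a definable set and~$\epsilon>0$, its rational points of height at most~$T$ are covered by~$O(T^\epsilon)$ blocks contained in the set, of degree bounded independently of~$T$. A block is a connected definable set which is open in the regular locus of a semialgebraic set, and the bound on the degree refers to this semialgebraic set.

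We apply this to the~$Z_i$ with~$\epsilon=1/(2\kappa)$. By~(G2), the conjugates of~$w_j$ give~$d_j$ points on our graphs, with distinct images in~$V$. They lie above~$O(d_j^{1/2})$ blocks. For large~$j$, two of them lie on the same graph and above the same block~$\mathcal B_j$. So~$s(t)$ is not constant on~$\mathcal B_j$, and one of its values is a conjugate of~$s_j$.

Suppose that~$t$ moves analytically on a curve cut out in a block by an affine subspace. Since~$\Xi$ is semialgebraic with finite fibres, $\xi(t)$ then stays on a complex algebraic curve of degree at most some~$D$, independent of~$j$.

\subsubsection{Conclusion}
By Proposition~\ref{prop:arcs}, some dense open~$V^\circ\subseteq V$ contains no origin of an arc of class~(a) for this~$D$. For large~$j$, the open subset~$\Omega=\{t\in\mathcal B_j:s(t)\in V^\circ\}$ is not empty. The map~$s$ is not locally constant on~$\Omega$. Otherwise one of its level sets would be open and closed in the connected set~$\mathcal B_j$.

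By analytic cell decomposition, there is then a point of~$\Omega$ near which~$\mathcal B_j$ is an analytic manifold, $(\xi,y)$ is analytic, and~$ds\neq0$. A general affine subspace of the appropriate dimension through this point cuts out a real analytic curve on which~$s$ is not constant. Complexifying its parameter, we obtain an arc of class~(a) with origin in~$V^\circ$. This contradiction proves Theorem~\ref{main}.\qed

\subsection{Proofs of the corollaries}
Here~$G=PGSp_{2g}$ is simple. So a subvariety~$W$ whose image is Hodge generic and of positive dimension is generic, and Proposition~\ref{prop:rank} gives~$\rk W=\min\{n,\dim W\}$.

\begin{proof}[Proof of Corollary~\ref{cor:forms}]
Let~$x_*=x_0$ correspond to~$A_0$. Let~$\eta$ be the element attached to the hyperplane~$\ker\omega_0$ as in example~(B), and take~$\xi_*=\xi_0=\mu_{x_0}+\eta$. Then~$F$ is the projectivised Hodge bundle. The eigenvalues of~$\xi_*$ on~$\fp^+$ are positive, so~$n=\dim F$.

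As~$\End(A_0)=\ZZ$, our pairs are the images of the $G(\QQ)^+$-translates of~$y_*$, and only one of them lies above a given point of~$S$. The closure of an infinite set of them therefore has a component whose image is Hodge generic and of positive dimension. By Theorem~\ref{main}(i), this component is~$F$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
Let~$x_0$ correspond to~$B$. Choose~$T_0$, defined over~$\Qb$ in case~(2), and normalise it as in~\S\ref{sec:levi}. For a point of~$\Sigma_b$, let~$A'\subseteq A_x$ be the abelian subvariety whose homology is the subspace killed by~$\fn_x$. It contains every abelian subvariety of type~$B$, so its dimension~$b'$ is at least~$b$.

Let~$\xi$ be attached to~$\Lie A'$ as in example~(B). It acts as~$2\mu_x$ on~$H_1(A')$ and by zero on the orthogonal complement. Both~$\fj_x$ and~$\fc_x$ preserve these two subspaces and commute with~$\mu_x$ on the first. Hence~$\xi\in\fa_x$, and~$(A_x,\Lie A')$ lies in the extended orbit.

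Given a dense subset of~$\Sigma_b$, we may assume that~$b'$ is constant on it. Let~$W$ be a component of the closure of these points which dominates~$V$. Theorem~\ref{main} gives
\[
b'(g-b')+c_{b'}\leq\dim W\leq b'(g-b')+\dim V.
\]
So~$\dim V\geq c_{b'}\geq c_b$. If~$\dim V=c_b$, then~$\rk W=\dim W=n$. By Theorem~\ref{height} and Northcott's theorem, the points of bounded degree of the orbit in a dense open subset of~$W$ then have finitely many images in~$V$. This proves~(2) and one half of~(1).

Conversely assume~$\dim V\geq c_b$, and let~$W$ be the full inverse image of~$V$ in the bundle of example~(B). Then~$\rk W=n$, so every dense open subset of~$W$ has an image under~$\beta$ with non-empty interior. Let~$\xi$ be attached to the first factor of a product~$A'\times A''$, where~$A'$ is CM of dimension~$b$. By real approximation, the $G(\QQ)^+$-translates of~$\xi$ are dense in the target of~$\beta$. Every point in the fibre of such a translate is the tangent space of a subvariety isogenous to~$A'$. These points are therefore Zariski dense in~$W$.
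\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lines}]
We use example~(B) with~$b=1$, so that~$n=2g-1$. If~$\dim W\geq n$, the last paragraph of the previous proof gives density.

Assume~$\dim W<n$. Then~$\dim V<2g-1=c_2$. By the previous proof, the points with~$b'\geq2$ are not Zariski dense in~$V$. At any other point, an elliptic curve of type~$B$ in~$A_x$ equals~$A'$, so its tangent line lies in the extended orbit. By Theorem~\ref{main} these lines are not Zariski dense in~$W$.
\end{proof}

\begin{thebibliography}{AGHM}
\bibitem[And]{And} Y.~Andr\'e, \emph{Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem[AGHM]{AGHM} F.~Andreatta, E.~Goren, B.~Howard, K.~Madapusi Pera, \emph{Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. 187 (2018).
\bibitem[ADEF]{ADEF} V.~Aslanyan, G.~Dill, S.~Eterovi\'c, G.~Fowler, \emph{Generic Zilber-Pink for Shimura varieties}, arXiv:2612.22702.
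\bibitem[Aut]{Aut} P.~Autissier, \emph{Un lemme matriciel effectif}, Math. Z. 273 (2013).
\bibitem[BM]{BM} B.~Bakker, S.~Mullane, \emph{Definable structures on flat bundles}, Bull. Lond. Math. Soc. 55 (2023).
\bibitem[BT]{BT} B.~Bakker, J.~Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e-Grothendieck period conjecture}, arXiv:2208.05182.
\bibitem[BD]{BD} F.~Barroero, G.~Dill, \emph{Distinguished categories and the Zilber-Pink conjecture}, Amer. J. Math. 147 (2025).
\bibitem[Bla]{Bla} D.~Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, Proc. Sympos. Pure Math. 55, Part 2 (1994).
\bibitem[BCFN]{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, J.~Nagloo, \emph{A differential approach to Ax-Schanuel, I}, arXiv:2102.03384.
\bibitem[BHKT]{BHKT} G.~B\"ockle, M.~Harris, C.~Khare, J.~Thorne, \emph{$\hat G$-local systems on smooth projective curves are potentially automorphic}, Acta Math. 223 (2019).
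\bibitem[Bou]{Bou} S.~Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).
\bibitem[DO]{DO} C.~Daw, M.~Orr, \emph{Unlikely intersections with $E\times$CM curves in $\cA_2$}, Ann. Sc. Norm. Super. Pisa 22 (2021).
\bibitem[De79]{Del79} P.~Deligne, \emph{Vari\'et\'es de Shimura}, Proc. Sympos. Pure Math. 33, Part 2 (1979).
\bibitem[De82]{Del82} P.~Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in Math. 900 (1982).
\bibitem[De85]{Del85} P.~Deligne, \emph{Le lemme de Gabber}, Ast\'erisque 127 (1985).
\bibitem[DGH]{DGH} V.~Dimitrov, Z.~Gao, P.~Habegger, \emph{Uniformity in Mordell-Lang for curves}, Ann. of Math. 194 (2021).
\bibitem[Fal]{Fal} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem[Far]{Far} L.~Fargues, \emph{L'isomorphisme entre les tours de Lubin-Tate et de Drinfeld et applications cohomologiques}, Progr. Math. 262 (2008).
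\bibitem[Gao]{Gao} Z.~Gao, \emph{Generic rank of Betti map and unlikely intersections}, Compos. Math. 156 (2020).
\bibitem[GH]{GH} Z.~Gao, P.~Habegger, \emph{The relative Manin-Mumford conjecture}, arXiv:2303.05045.
\bibitem[GR14]{GR14} \'E.~Gaudron, G.~R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. 163 (2014).
\bibitem[GR23]{GR23} \'E.~Gaudron, G.~R\'emond, \emph{Nouveaux th\'eor\`emes d'isog\'enie}, M\'em. Soc. Math. Fr. 176 (2023).
\bibitem[GS]{GS} P.~Griffiths, W.~Schmid, \emph{Locally homogeneous complex manifolds}, Acta Math. 123 (1969).
\bibitem[KUY]{KUY} B.~Klingler, E.~Ullmo, A.~Yafaev, \emph{The hyperbolic Ax-Lindemann-Weierstrass conjecture}, Publ. Math. IH\'ES 123 (2016).
\bibitem[MW]{MW} D.~Masser, G.~W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. 215 (1994).
\bibitem[Mil]{Mil} J.~S.~Milne, \emph{Canonical models of (mixed) Shimura varieties and automorphic vector bundles}, Perspect. Math. 10 (1990).
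\bibitem[Mum]{Mum} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
\bibitem[OAI]{OAI} OpenAI, \emph{The $E\times$CM component of Zilber-Pink for curves in $\cA_2$}, preprint, 24 September 2026, github.com/openai/math.
\bibitem[Orr]{Orr} M.~Orr, \emph{Families of abelian varieties with many isogenous fibres}, J. Reine Angew. Math. 705 (2015).
\bibitem[Pil]{Pil} J.~Pila, \emph{On the algebraic points of a definable set}, Selecta Math. 15 (2009).
\bibitem[PS]{PS} J.~Pila, T.~Scanlon, \emph{Effective transcendental Zilber-Pink for variations of Hodge structures}, arXiv:2105.05845.
\bibitem[PST]{PST} J.~Pila, A.~Shankar, J.~Tsimerman, \emph{Canonical heights on Shimura varieties and the Andr\'e-Oort conjecture}, with an appendix by H.~Esnault and M.~Groechenig, arXiv:2109.08788.
\bibitem[Ric]{Ric} R.~Richard, \emph{Pink and mixed hybrid conjecture for $\cA_g$}, arXiv:2612.15064.
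\bibitem[RY1]{RY1} R.~Richard, A.~Yafaev, \emph{Height functions on Hecke orbits and the generalised Andr\'e-Pink-Zannier conjecture}, arXiv:2109.13718.
\bibitem[RY2]{RY2} R.~Richard, A.~Yafaev, \emph{Generalised Andr\'e-Pink-Zannier conjecture for Shimura varieties of abelian type}, arXiv:2111.11216.
\bibitem[RY3]{RY3} R.~Richard, A.~Yafaev, \emph{Heights on `hybrid orbits' in Shimura varieties}, arXiv:2406.20013.
\bibitem[Sei]{Sei} A.~Seidenberg, \emph{Abstract differential algebra and the analytic case, I, II}, Proc. Amer. Math. Soc. 9 (1958) and 23 (1969).
\bibitem[Tsi]{Tsi} J.~Tsimerman, \emph{The Andr\'e-Oort conjecture for $\cA_g$}, Ann. of Math. 187 (2018).
\bibitem[YZ]{YZ} X.~Yuan, S.-W.~Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. 187 (2018).
\end{thebibliography}

\end{document}
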